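\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{Prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{oss}[lem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Per}{\operatorname{Per}}

\begin{document}

\title{\textbf{Generic regularity in dimension 12 for CMC hypersurfaces with strictly minimising cones}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a hypersurface in $\R^{12}$ that minimises area, or the constant-mean-curvature functional, is locally a limit of minimisers that can be singular only where a tangent cone comes from a non-quadratic minimising cone in $\R^8$ or $\R^9$. No such cone is known. More generally, smooth approximation holds in $\R^{12}$ if the minimising cones in $\R^8$ and $\R^9$ are finite in number and, up to Euclidean factors, regular, strictly stable and strictly minimising. No integrability is assumed. In $\R^{n+1}$, $n\geq 12$, the same hypothesis gives approximations whose singular sets are $\mathcal H^{n-11}$-null.
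\end{abstract}

\section{Introduction}

Area-minimising hypersurfaces can be singular once the ambient dimension reaches $8$. It is conjectured that a small perturbation of the data always removes the singularities. Hardt--Simon \cite{HS} proved this in $\R^8$, Chodosh--Mantoulidis--Schulze \cite{CMS} in dimensions $9$ and $10$, and Chodosh--Mantoulidis--Schulze--Wang \cite{CMSW} in dimension $11$. In dimension $n+1\geq 12$, \cite{CMSW} bounds the dimension of the generic singular set by $n-10-\epsilon_n$. (For the contrasting picture in higher codimension see \cite{Liu}.)

The same question arises for constant-mean-curvature (CMC) boundaries that minimise
\[J_\lambda(E)=\Per(E)-\lambda|E|,\qquad \lambda\in\R.\]
Bellettini--Leskas \cite{BL} obtained smooth local approximations near a singular point with a regular tangent cone, which settles dimension $8$. A one-sided version is in \cite{Les}.

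Dimension $12$ presents two separate difficulties, already for $\lambda=0$. First, minimising cones in $\R^8$ and $\R^9$ are not classified, and they might fail to be strictly stable, strictly minimising or integrable \cite[Remark 1.8]{CMSW}. Second, the estimates of \cite{CMSW} do not remove even the most familiar singularity, the Simons cone times $\R^4$. We overcome the second difficulty and dispense with integrability.

Throughout, $\partial E$ is the closure of the reduced boundary. A quadratic cone is one of the cones $\{q|x'|^2=p|x''|^2\}\subset\R^{p+1}\times\R^{q+1}$.

\begin{thm}\label{thm:12}
Let $E$ minimise $J_\lambda$ in an open set $U\subset\R^{12}$. Let $B\subset\subset\hat B\subset\subset U$ be balls, where the radius $R$ of $\hat B$ satisfies $|\lambda|R<11$. There exist sets $E_j\subset E$ that minimise $J_\lambda$ in $B$, with $\partial E_j\to\partial E$ in $B$ (as currents, as varifolds and locally in Hausdorff distance), and with the following property. At every singular point of $\partial E_j$ in $B$, some tangent cone has the form $C\times\R^3$, where $C\subset\R^9$ is a non-flat minimising cone that is neither quadratic nor the product of a quadratic cone with a line. In particular, if no such $C$ exists then every $\partial E_j$ is smooth in $B$.
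\end{thm}

The proof applies to many other cones. Let $C\subset\R^{m+1}$ be a non-flat minimising cone that is regular, that is, smooth away from $0$. Let $\mu_1$ and $\phi_1>0$ be the first eigenvalue and eigenfunction of $-\Delta-|A|^2$ on its link, and set
\[\gamma=\gamma(C)=\tfrac{m-2}{2}-\sqrt{\tfrac{(m-2)^2}{4}+\mu_1}.\]
One always has $\gamma>1$. If $m=7$ then $\gamma\geq2$, with equality only for quadratic cones \cite{Per}. We call $C$ \emph{strict} if it is strictly stable and strictly minimising. By \cite[Theorem 3.2]{HS} this means that $\gamma<\frac{m-2}2$ and that the Hardt--Simon leaves on both sides are asymptotic to graphs of non-zero multiples of $|x|^{-\gamma}\phi_1$. Minimising quadratic cones are strict (see \cite[Appendix A]{CMSW}).

\begin{thm}\label{thm:gen}
Let $n\geq11$, and let $\cC$ be a finite set of cones $C\times\R^k\subset\R^{n+1}$ with $C$ a strict cone in $\R^8$ or $\R^9$. Let $E,B,\hat B$ be as in Theorem \ref{thm:12}, now in $\R^{n+1}$ and with $|\lambda|R<n$. Then $E$ is approximated in the same sense by minimisers $E_j\subset E$ such that, at $\mathcal H^{n-11}$-almost every singular point of $\partial E_j$ in $B$, some tangent cone splits off $\R^{n-8}$ and is not congruent to an element of $\cC$.
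\end{thm}

Since $\mathcal H^0$ is the counting measure, Theorem \ref{thm:12} is a special case. Both theorems follow from a result on monotone families. The spine of a cone is the space of translations that preserve it.

\begin{thm}\label{thm:fam}
Let $E_t$, for $t$ in an interval, minimise $J_\lambda$ in an open set $U\subset\R^{n+1}$. Assume that, for some $c>0$ and all $t<t'$, we have $E_{t'}\subset E_t$ and $\dist(\partial E_t\cap U,\partial E_{t'}\cap U)\geq c(t'-t)$. Let $s\geq0$ be an integer. Let $\cC$ be a finite set of cones $C\times\R^k\subset \R^{n+1}$, with $C$ strict and $k\geq s+3$, each of which satisfies
\begin{itemize}
\item[(a)] $k<s+2+\gamma(C)$, or
\item[(b)] $k=s+4$ and $C\subset\R^8$ is quadratic.
\end{itemize}
Let $K$ be the set of singular points of the $\partial E_t$ at which every tangent cone with spine of dimension at least $s+3$ is congruent to an element of $\cC$. Then $\mathcal H^s(K\cap\partial E_t)=0$ for almost every $t$.
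\end{thm}

\begin{oss}
Taking $s=0$ shows that $C\times\R^3$ is non-generic for every strict cone $C$, in every ambient dimension.
\end{oss}

\begin{oss}
We do not prove the full conjecture in dimension $12$. To our knowledge all known minimising cones in $\R^8$ and $\R^9$ are quadratic, up to Euclidean factors. If the minimising cones in these two dimensions are finite in number up to congruence and are strict up to Euclidean factors, then Theorem \ref{thm:gen} gives smooth approximation in $\R^{12}$. Our proof does not treat cones that are not strict.
\end{oss}

We now outline the argument. As in \cite{CMS} (compare \cite{FRS}), one weighs the dimension of $K$ against the rate at which the leaves through two nearby singular points approach each other. Near $C\times\R^k$ these numbers are $k$ and $1+\gamma$. The improvement in \cite{CMSW} comes from the decay of the distance to the cone, and it is limited by the slowest decaying Jacobi field of $C$.

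We study instead the \emph{tilt}, the normal component of translations along the spine. It does not see deformations of the cross-section. We show that either $K$ loses a dimension or the tilt decays almost linearly, which proves case (a). Case (b) is borderline in both alternatives. We settle one by replacing translations with rigid motions that follow the bending of the spine. We settle the other by a second blow up along a hyperplane of the spine.

The main step is to prove that the tilt does not concentrate at the singular set (Proposition \ref{prop:tame}). The non-concentration estimates of Simon \cite{Sim94} and Sz\'ekelyhidi \cite{Sze} compare the hypersurface with an explicit model. The tilt can be far smaller than the distance to such a model, so we compare the hypersurface with its own translates. Moving the singular point onto a supposed neck, and then blowing up, shows that the neck is not there. The other tools are familiar: estimates by scaling \cite{Sim97}, a three-annulus argument in the manner of Simon \cite{Sim94}, and the Liouville theorem of Edelen--Sz\'ekelyhidi \cite{ES}.

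\section{A monotone family of CMC Plateau problems}

A \emph{sequence of minimisers} consists of sets $E_j$ that minimise $J_{\lambda_j}$ in $B_{R_j}$, where $\lambda_j\to0$ and $R_j\to\infty$. We pass to subsequences without comment. Such a sequence converges to an entire perimeter minimiser, smoothly on the regular part, and densities are upper semicontinuous (see \cite{Mag}). The regularity scale
\[\varrho_E(p)=\sup\{r:\ \partial E\cap B_r(p)\text{ is smooth with }|A|\leq 1/r\}\]
is continuous under this convergence. We identify cones with the sets they bound. We will repeatedly use the following fact.

\begin{itemize}
\item[(MP)] Two entire minimising boundaries coincide if one contains the other, or if they meet and one lies on one side of the other. The regular part of such a boundary is connected. See \cite{BG,Sim87}.
\end{itemize}

\begin{Prop}\label{prop:family}
Let $E,B,\hat B$ be as in Theorem \ref{thm:gen}. For small $t>0$ there are sets $E_t\subset E$ that satisfy the hypotheses of Theorem \ref{thm:fam} in $B$, with $E_t\to E$ in $B$ as $t\to0$.
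\end{Prop}

\begin{proof}
Let $B'\subset\subset U$ be a slightly larger ball concentric with $\hat B$, and let $\Omega=\operatorname{int}(E)\cap B'$. Set $I=\Omega\setminus\overline{\hat B}$ and $O=\Omega\cup\hat B$. For an open set $A$ let $A_{(t)}=\{\dist(\cdot,A^c)>t\}$. Let $E_t$ be the largest minimiser of $J_\lambda$ in $\R^{n+1}$ among sets $F$ with $I_{(t)}\subset F\subset O_{(t)}$. For small $t$ there is no constraint in $B$.

Since $J_\lambda(F\cap F')+J_\lambda(F\cup F')\leq J_\lambda(F)+J_\lambda(F')$, the largest minimiser exists and is monotone in both obstacles. Translation invariance then gives $E_{t'}+z\subset E_t$ for $|z|\leq t'-t$. This is the required separation.

For $t=0$ the only minimiser is $\Omega$. Indeed, any minimiser is a minimiser in $B'$ that agrees with $E$ outside $\hat B$. By analyticity the two boundaries share all components of their regular parts that leave $\overline{\hat B}$. There are no other components, by comparison with spheres, because $|\lambda|R<n$.

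A point of $\partial E$ nearest to a point of $\Omega$ is regular, and the normal exponential map has Jacobian at most $(1+|\lambda|t/n)^n$. Hence $|\Omega\setminus\Omega_{(t)}|\leq t\Per(\Omega)+o(t)$ for almost every choice of the radius of $B'$. The coarea formula gives $\liminf_{t\to0}J_\lambda(\Omega_{(t)})\leq J_\lambda(\Omega)$. As $\Omega_{(t)}$ competes with $E_t$, the increasing limit of $E_t$ is a minimiser for $t=0$. It therefore equals $\Omega$.
\end{proof}

Theorem \ref{thm:gen} follows from Proposition \ref{prop:family} and Theorem \ref{thm:fam} with $s=n-11$. Indeed, strict cones in $\R^9$ and non-quadratic strict cones in $\R^8$ satisfy (a). The rest of the paper proves Theorem \ref{thm:fam}.

\section{Cylindrical cones, Jacobi fields, Liouville theorems}

Fix $\bC=C\times\R^k$ with $C\subset\R^{m+1}$ strict, and write points as $(x,y)\in\R^{m+1}\times\R^k$. Fix an exponent $a$ with
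\[\gamma<a<\tfrac{m-2}2.\]
A Jacobi field on the regular part of $\bC$ is \emph{regular} if $|x|^a|v|$ is locally bounded. We recall the separation of variables from \cite{Sim94}, \cite{Sze} and \cite[Section 3]{CMSW}.

Let $|x|^{\alpha_i}\phi_i$ be the homogeneous Jacobi fields on $C$ with $-\gamma=\alpha_1<\alpha_2\leq\dots$, and put $\psi=|x|^{-\gamma}\phi_1$. For each homogeneous polynomial $P$ on $\R^k$ there is a unique Jacobi field $|x|^{\alpha_i}\phi_i\,p(|x|^2,y)$ of degree $\alpha_i+\deg P$, with $p$ a polynomial and $p(0,y)=P(y)$. We call these fields \emph{modes}, and for $i=1$ we denote them by $V_P$. Their degrees form a discrete set $\cD$, which contains $0$ and $1$. Modes with different $i$ or different degrees are orthogonal in $L^2(\bC\cap B_\rho)$. Every regular Jacobi field on a ball about $0$ is an $L^2_{\rm loc}$-convergent sum of modes.

If $C\subset\R^8$ is quadratic, the exponents $\alpha_i\leq1$ are $-2,0,1$, and the last two come from translations and rotations \cite{SS}. In that case:
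\begin{equation}\label{eq:quad}
\begin{gathered}
\cD\cap(0,1)=\emptyset,\text{ and each regular field of degree $1$}\\
\text{is the sum of a rotation field and a mode $V_P$ with $P$ cubic.}
\end{gathered}
\end{equation}

Let $T=T(x)$ be the continuous function whose level set $\{T=t\}$ is the Hardt--Simon leaf asymptotic to the graph of $t\psi$, times $\R^k$. Thus $\{T=0\}=\bC$. A \emph{model} is a hypersurface congruent to one of these level sets. On each level set $\varrho$ is comparable to $|x|$.

For two minimisers, an exponent $b>0$ and a set $W$ we put
\[\|E,F\|_{b,W}=\sup_{p\in\partial E\cap W}h(p)\big(\varrho_E(p)+h(p)\big)^b,\qquad h(p)=\dist(p,\partial F).\]

\begin{lem}\label{lem:liou}
Let $M=\{T=t\}$ and let $F$ be a non-trivial entire perimeter minimiser.
\begin{itemize}
\item[(i)] If $\limsup T\leq t$ on $\partial F$ as $|x|\to\infty$, uniformly in $y$, then $T\leq t$ on $\partial F$. The same holds with the inequalities reversed.
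\item[(ii)] If $\|M,F\|_{a,\R^{n+1}}$ or $\|F,M\|_{a,\R^{n+1}}$ is finite, then $\partial F=M$.
\item[(iii)] A Jacobi field $v$ on $M$ with $\varrho^a|v|$ bounded vanishes.
\end{itemize}
\end{lem}

\begin{proof}
(i) If $t'=\sup_{\partial F}T>t$, then $|x|$ is bounded along a maximising sequence. A limit of translates of $\partial F$ in $y$ touches $\{T=t'\}$ from one side, so it equals this level set by (MP). This contradicts the hypothesis.

(ii) Take $(x_j,y_j)\in\partial F$ with $|x_j|\to\infty$, and dilate by $1/|x_j|$ about $(0,y_j)$. The limit contains $\bC$ or is contained in it, so it equals $\bC$. Hence for large $|x|$ the boundary $\partial F$ is a single graph over $M$, with $\varrho_F$ comparable to $|x|$. Its height is $O(|x|^{-a})=o(|x|^{-\gamma})$. Now apply (i) from both sides.

(iii) On $\bC$ this follows from the expansion, since all degrees exceed $-a$. On a smooth leaf the Jacobi field $u=|x\cdot\nu|$ is comparable to $|x|^{-\gamma}$, because $C$ is strict. So $v/u\to0$ as $|x|\to\infty$. If $v\neq0$, a limit of translates of $v/u$ in $y$ attains a non-zero extremum, contrary to the strong maximum principle.
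\end{proof}

\begin{lem}\label{lem:lin}
Regular Jacobi fields satisfy $\sup_{B_{1/2}}|x|^a|v|\lesssim\int_{\bC\cap B_1}|v|$. A non-negative regular Jacobi field on all of $\bC$ is a multiple of $\psi$.
\end{lem}

\begin{proof}
Interior estimates give $|x|^n|v|\lesssim\int_{\bC\cap B_1}|v|$ in $B_{3/4}$. Suppose the first assertion fails along a sequence. Points that nearly maximise $(\frac34-|p|)^{n-a}|x|^a|v|$ then have $|x|=o(\frac34-|p|)$. Dilating by $1/|x|$ at these points contradicts Lemma \ref{lem:liou}(iii).

A mode $w$ of degree $\beta$ satisfies $|w|\lesssim R^{\beta+\gamma}\psi$ in $B_R$. If $v\geq0$ it follows that $|\int_{B_R}vw|\lesssim R^{\beta+\gamma}\int_{B_R}v\psi$. So the coefficient of $w$ in $v$ is $O(R^{-\beta-\gamma})$, and it vanishes unless $\beta=-\gamma$.
\end{proof}

In particular regular fields are closed under $L^1_{\rm loc}$ convergence. Also, a bound $\int_{B_\rho}|v|\lesssim\rho^{n+\beta}$ for large $\rho$ excludes all degrees above $\beta$, and the same bound for small $\rho$ excludes all degrees below $\beta$.

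We quote two further results. Fix $c_n>0$ so small that every ball $B_r(p)$ centred on an entire minimising boundary contains a point with $\varrho>2c_nr$.

\begin{itemize}
\item[(ES)] An entire minimising boundary that lies on one side of $\bC$ is a level set of $T$ \cite{ES}.
\item[(PJ)] There is $\kappa_n>1$ such that every positive Jacobi field $u$ on the regular part of any non-flat minimising cone in $\R^{n+1}$ satisfies
\[\sup_{\overline B_1\cap\{\varrho\geq c_n\}}u\ \lesssim\ \theta^{\kappa}\inf_{B_\theta}u\qquad(0<\theta<1)\]
with $\kappa=\kappa_n$ and a dimensional constant. On $\bC$ any $\kappa<\gamma$ is allowed, with a constant depending on $\bC$ and $\kappa$. See \cite{Sim08}, \cite[Section 4]{Wang} and \cite{CMSW}.
\end{itemize}

\section{Non-concentration}

Let $E_j\to\bC$ be a sequence of minimisers and let $0<N_j\to0$. We call $(E_j)$ \emph{$N_j$-tame} if every limit of $(\partial E_j-p_j)/\ell_j$ is a model whenever $p_j\in\partial E_j$ is bounded and
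\[\ell_j\to0,\qquad\varrho_{E_j}(p_j)=O(\ell_j),\qquad N_j=o(\ell_j^{1+a}).\]
The constant sequence $\bC$ is tame for any $N_j$. Tameness persists if $N_j$ is increased.

\begin{lem}\label{lem:nc}
Let $(E_j)$ be $N_j$-tame. Let $F_j\to\bC$ be a sequence of minimisers whose mean curvatures differ from those of $E_j$ by $o(N_j)$. Suppose that $\|E_j,F_j\|_b=O(N_j)$ locally in $B_R$, for some $b>a$ and $R\leq\infty$. Then $\|E_j,F_j\|_a=O(N_j)$ locally in $B_R$. The graph functions of $\partial F_j$ over $\partial E_j$, divided by $N_j$, converge to a regular Jacobi field $v$, and
\[N_j^{-1}|(E_j\Delta F_j)\cap B_\rho|\to\int_{\bC\cap B_\rho}|v|\qquad(\rho<R).\]
\end{lem}

By Lemma \ref{lem:apriori}(i), the hypothesis holds with $b=n$ if $|E_j\Delta F_j|=O(N_j)$ locally.

\begin{proof}
Fix $R'<R$, and let $M_j$ be the supremum of $(R'-|p|)^{b-a}h(\varrho+h)^a$ on $\partial E_j\cap B_{R'}$. Suppose that $M_j/N_j\to\infty$. Choose $p_j$ where at least $M_j/2$ is attained, and put $\delta_j=R'-|p_j|$, $h_j=h(p_j)$ and $\ell_j=\varrho(p_j)+h_j$. Since $h_j\ell_j^b=O(N_j)$,
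\begin{equation}\label{eq:scales}
\ell_j=o(\delta_j),\qquad M_j\leq2\delta_j^{b-a}\ell_j^{1+a}.
\end{equation}
By tameness $(\partial E_j-p_j)/\ell_j$ converges to a model $M$. After this dilation we have $h(\varrho+h)^a\leq3h_j/\ell_j$ on larger and larger balls.

If $h_j/\ell_j$ has a positive limit, the limit of the dilated $F_j$ contradicts Lemma \ref{lem:liou}(ii). If $h_j/\ell_j\to0$, the dilated $\partial F_j$ also converge to $M$, by (MP). Their graph functions divided by $h_j/\ell_j$ converge to a non-zero function $v$ with $\varrho^a|v|\leq3$. The difference of the mean curvatures contributes $o(N_j)\ell_j^2/h_j\to0$ to the equation. So $v$ is a Jacobi field, contrary to Lemma \ref{lem:liou}(iii). This proves the bound. Convergence to a regular field follows from elliptic estimates.

For the last assertion let $\tau_j=N_j^{1/(1+a)}$ and $\epsilon>0$. In a model, $\{\varrho\leq\theta\}$ lies within $O(\theta)$ of a $k$-plane. We fix $\theta$ small and apply tameness at the scales $\theta^i$. This shows that, locally,
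\begin{equation}\label{eq:cover}
\{\varrho_{E_j}\leq r\}\text{ is covered by $O(r^{-k-\epsilon})$ balls of radius $r$, for }r\geq\tau_j.
\end{equation}
We have $h=O(\tau_j)$. By (MP) and continuity in the scale, $E_j$ and $F_j$ therefore have the same blow ups about points of $\partial E_j$ at all scales much larger than $\tau_j$. Hence, for $\Lambda$ large, $E_j\Delta F_j$ lies within $\Lambda\tau_j$ of $\partial E_j$, and where $\varrho\geq\Lambda^2\tau_j$ it is the region under a graph of height $O(N_j\varrho^{-a})$. By \eqref{eq:cover}, the part of $E_j\Delta F_j$ near $\{\varrho\leq r\}$ has volume $O(N_jr^{m-a-\epsilon}+\tau_j^{m+1-\epsilon})$. Divide by $N_j$, let $j\to\infty$ and then let $r\to0$.
\end{proof}

\begin{lem}\label{lem:tilt}
Let $(E_j)$ be $N_j$-tame, and let $X_j$ be Killing fields that converge to a constant vector $z$ in the spine. Suppose that $|E_j\Delta\exp(\xi X_j)E_j|=O(N_j)$ locally, uniformly for $|\xi|\leq1$. This holds in particular if $X_j\cdot\nu=O(N_j)$ in $L^2_{\rm loc}(\partial E_j)$. Then $X_j\cdot\nu/N_j$ converges strongly in $L^2_{\rm loc}$ to a regular Jacobi field.
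\end{lem}

\begin{proof}
Let $p\in\partial E_j$ have $\varrho=\varrho(p)\geq\Lambda\tau_j$. By Lemma \ref{lem:nc} and gradient estimates, near $p$ the moved boundaries are graphs over $\partial E_j$ with height $O(N_j\varrho^{-a})$ and slope $O(N_j\varrho^{-a-1})$. The signed distance from $p$ to the moved boundary is thus $O(N_j\varrho^{-a})$, and its derivative in $\xi$ is $-X_j\cdot\nu(p)+O(N_j\varrho^{-a-1})$. Integrating over an interval of length comparable to $\varrho$ gives $|X_j\cdot\nu|\lesssim N_j\varrho^{-a-1}$. By \eqref{eq:cover},
\[\int_{\{\varrho\leq r\}}(X_j\cdot\nu)^2\lesssim N_j^2r^{m-2a-2-\epsilon}+\tau_j^{m-\epsilon}\]
locally. Since $2a+2<m$, we get strong convergence to a Jacobi field $W$. The fields $\int_0^\xi W(\cdot+\xi'z)\,d\xi'$ are regular by Lemma \ref{lem:nc}. Hence so is $W$.
\end{proof}

\begin{lem}\label{lem:cone}
Let $E_j\to\bC$ be a sequence of minimisers and let $0<N_j\to0$, with $\lambda_j=o(N_j)$ and $\|\bC,E_j\|_{n,B_4}=O(N_j)$. Let $V$ be the limit field given by Lemma \ref{lem:nc}. Let $p_j\in\partial E_j\cap B_2$ converge to $q$, and let $\ell_j\to0$ with $\varrho(p_j)=O(\ell_j)$. Every limit of $(\partial E_j-p_j)/\ell_j$ is a model in each of the following cases:
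\begin{itemize}
\item[(i)] $N_j=O(\ell_j^{1+a})$;
\item[(ii)] $V$ is the sum of a mode $V_P$ and a rotation field, and $P(q)\neq0$.
\end{itemize}
\end{lem}

\begin{proof}
The point $q$ lies on the spine. Write $p_j=(x_j,y_j)$ and blow up about $(0,y_j)$ at scale $\ell_j+|x_j|$. It is enough to show that the limit is a level set of $T$, because $\varrho(p_j)=O(\ell_j)$ then forces $|x_j|=O(\ell_j)$. In case (i) this follows from Lemmas \ref{lem:nc} and \ref{lem:liou}(ii).

In case (ii) assume $P(q)>0$, and call a point of $\partial E_j$ negative if $T<0$ there. By (ES) it suffices to show that negative points do not accumulate at $q$. Suppose that they do.

Since $V>0$ near $q$, negative points in a fixed neighbourhood of $q$ have $|x|=o(1)$. Let $L_j\to\infty$ slowly. Start at a negative point tending to $q$. As long as possible, move to a negative point within distance $L_j|x|$ at which $|x|$ is more than twice as large. We stop at negative points $(x_j',y_j')\to q$. Put $q_j=(0,y_j')$ and $\omega_j=|x_j'|$. The limit of $(\partial E_j-q_j)/\omega_j$ has $T\geq0$ where $|x|>2$, and so everywhere by Lemma \ref{lem:liou}(i). It also contains a point with $T\leq0$, so it equals $\bC$. By the monotonicity formula, all limits about $q_j$ at scales between $\omega_j$ and $1$ are cones.

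Choose $\beta\in(-1-\gamma,0)$ with $\cD\cap(-\gamma,1+\beta]=\emptyset$, and set
\[f_j(r)=r^{-n-1}|(E_j\Delta\bC)\cap B_r(q_j)|+N_j.\]
Given $r_j\to0$ with $r_j\geq\omega_j$, let $r_j'$ maximise $r^{-\beta}f_j(r)$ on $[r_j,1]$. For fixed small $r$ the limit of $f_j(r)/N_j$ is comparable to $r^{-1-\gamma}$, so $r_j'\to0$. For each $R\geq1$ and large $j$ we thus have $f_j(Rr_j')\leq R^\beta f_j(r_j')$. This gives $N_j=o(f_j(r_j'))$. It also gives $f_j(r_j')\to0$, since the limit at scale $r_j'$ is a cone.

Lemma \ref{lem:nc} at scale $r_j'$ now yields a non-zero regular field whose degrees are at most $1+\beta$, that is, a multiple of $\psi$. Maximality of $r_j'$ then forces $r_j'/r_j\to1$. So at every such scale $r_j$ the normalised graph converges to a non-zero multiple of $\psi$. The multiple is positive if $r_j\to0$ slowly. By continuity in the scale it is positive for $r_j=\omega_j$ as well. This is impossible, because $(x_j',y_j')$ is negative.
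\end{proof}

By (i), any sequence with $\lambda_j=o(N_j)$ and $|E_j\Delta\bC|=O(N_j)$ locally is $N_j$-tame.

\section{Decay of the tilt}\label{sec:tilt}

In this section $E$ is one of the sets $E_t$, the origin belongs to $K\cap\partial E$, and $E^r=E/r$. We fix $\bC\in\cC$ congruent to some tangent cone at $0$. A \emph{copy} of $\bC$ is a congruent cone with vertex $0$. When a sequence converges to a copy, we rotate coordinates so that the limit is $\bC$.

For a positive function $f(r)$, we call an exponent $\beta$ \emph{forbidden} if there is no sequence $r_j\to0$ with
\begin{equation}\label{eq:window}
f(\rho r_j)\leq2\rho^\beta f(r_j)\qquad\text{for all }\rho\in[1/j,j].
\end{equation}
Lemma \ref{lem:rate} turns forbidden exponents into growth bounds.

In case (b) of Theorem \ref{thm:fam} we first need a dichotomy of the kind used in \cite{CMSW}. Define
\[\cE(r)=r^{1/2}+\min\{|(E^r\Delta\bC')\cap B_1|:\ \bC'\text{ a copy of }\bC\}.\]

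\begin{lem}\label{lem:excess}
In case (b), one of the following holds.
\begin{itemize}
\item \emph{Fast case:} $\cE(r)=O(r^\beta)$ for some $\beta>0$.
\item \emph{Slow case:} $r^\beta=o(\cE(r))$ for all $\beta>0$. Moreover, let $r_j\to0$ with $E^{r_j}\to\bC$, and let $\bC_j$ be the optimal copies. Then $|E^{r_j}\Delta\bC_j|=O(\cE(r_j))$ locally. The graphs over $\bC_j$, divided by $\cE(r_j)$, converge to the sum $V$ of a rotation field and a mode $V_P$, where $P\neq0$ is cubic.
\end{itemize}
\end{lem}

\begin{proof}
Suppose that \eqref{eq:window} holds for $\cE$ with $|\beta|>0$ small. The limit of $E^{r_j}$ is a cone, so $\cE(r_j)\to0$. Taking $\rho$ large gives $r_j^{1/2}=o(\cE(r_j))$. The optimal copies at scales $r_j$ and $\rho r_j$ differ by a rotation of size $O(\cE(r_j))$. Lemma \ref{lem:nc} thus gives a regular field $V$ on $\bC$. Its $L^1(B_\rho)$-distance from the rotation fields equals $1$ for $\rho=1$ and is at most $2\rho^{n+1+\beta}$ for all $\rho$. This requires $1+\beta\in\cD$. So all small $\beta\neq0$ are forbidden.

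If we are not in the fast case, Lemma \ref{lem:rate} gives the lower bound on $\cE$. It also gives $\cE(\rho r)\lesssim\max(\rho^\beta,\rho^{-\beta})\cE(r)$ for small $\beta>0$ and small $r,\rho r$. The same argument now shows that $V$ has degree $1$ and is not a rotation field. We conclude by \eqref{eq:quad}.
\end{proof}

In the fast case, summing over dyadic scales shows that the tangent cone is unique. We take it to be $\bC$, and then $|E^r\Delta\bC|=O(r^\beta)$ locally. By Lemmas \ref{lem:cone}(i) and \ref{lem:tilt},
\begin{equation}\label{eq:fast}
y\cdot\nu=O(r^\beta)\quad\text{in }L^2(\partial E^r\cap B_1),\text{ for each $y$ in the spine.}
\end{equation}
In the slow case the same lemmas show that, for $y_j\to y$ with $y_j$ in the spine of $\bC_j$,
\begin{equation}\label{eq:slow}
y_j\cdot\nu/\cE(r_j)\to-\partial_yV\quad\text{strongly in }L^2_{\rm loc}.
\end{equation}
Here $\partial_yV$ is the sum of $V_{\partial_yP}$ and a translation field. These two are orthogonal and have degree $0$.

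\medskip

We now define the tilt. For a Killing field $X$ on $E^r$ put
\[\|X\|_\rho^2=\rho^{-n}\int_{\partial E^r\cap B_\rho}(X\cdot\nu)^2.\]
There are three settings. In each we split a space of Killing fields as $L_r\oplus H_r$, orthogonally for $\|\cdot\|_1$, with $\dim L_r=d\geq s+3$.
\begin{itemize}
\item[(I)] \emph{Any $\bC$, $d=k$.} The space consists of the constant fields. $L_r$ is spanned by the $d$ lowest eigenvectors of $\|\cdot\|_1^2$, and $H_r$ by the others.
\item[(II)] \emph{Fast case of (b), $d=k$.} Let $\mathfrak m\subset\mathfrak{so}(n+1)$ be a complement of the stabiliser of $\bC$. The space is $\R^{n+1}\oplus\mathfrak m$. We take $H_r=(\R^{m+1}\times\{0\})\oplus\mathfrak m$, and $L_r$ is its orthogonal complement.
\item[(III)] \emph{Slow case of (b), $d=k-1$.} The definition is as in (I).
\end{itemize}
The tilt is
\[\sigma(r)=\max\{\|X\|_1:\ X\in L_r,\ |X(0)|=1\}.\]
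We make one modification. Fix a small $L^1(B_1)$-neighbourhood of the copies of $\bC$, whose closure contains no copy of an element of $\cC$ not congruent to $\bC$. When $E^r$ lies outside it we set $\sigma(r)=1$. Since $0\in K$ and $d\geq s+3$, we have $\sigma(r_j)\to0$ exactly when $E^{r_j}$ approaches the copies of $\bC$.

We regard a field $X$ on $E^{\rho r}$ as the field $X(\cdot/\rho)$ on $E^r$. Restricting the integral to a smaller ball gives $\sigma(r')\lesssim_L\sigma(r)$ for $r'\in[r/L,r]$ and $r$ small. In particular $\sigma$ is either positive or identically zero near $0$.

\begin{Prop}\label{prop:tame}
In any of the three settings, let $r_j\to0$ and $0<N_j\to0$. Suppose that $\sigma(Rr_j)=O(N_j)$ for each $R\geq1$. Then $E_j=E^{r_j}$ is $N_j$-tame.
\end{Prop}

\begin{proof}
Fix $R\geq1$. The spaces $L_{100Rr_j}$ converge to a $d$-dimensional subspace $Y$ of the spine. Let $\mathcal G_j$ be the set of rigid motions $\exp X$ with $X\in L_{100Rr_j}$ and $|X(0)|\leq3R$. The volume swept out by $\partial E_j$ under the flow of $X$ is controlled by $\int|X\cdot\nu|$. So Lemma \ref{lem:apriori}(i) gives
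\begin{equation}\label{eq:weak}
\|E_j,gE_j\|_{n,B_{10R}}=O(N_j)\qquad\text{uniformly for }g\in\mathcal G_j.
\end{equation}
Let $M_j$ be the supremum of $(R-|p|)^{n-a}h(\varrho+h)^a$ over $p\in\partial E_j\cap B_R$ and over all $g\in\mathcal G_j$, where $h=\dist(p,g\partial E_j)$.

\smallskip
\emph{Claim.} Let $p_j\in\partial E_j\cap B_R$ and $\delta_j=R-|p_j|$. Suppose that
\[\ell_j=o(\delta_j),\qquad\varrho(p_j)=O(\ell_j),\qquad M_j+N_j=O(\delta_j^{n-a}\ell_j^{1+a}).\]
Then every limit of $(\partial E_j-p_j)/\ell_j$ is a model.

\smallskip
Assume the claim. If $M_j/N_j\to\infty$, we choose nearly optimal $p_j$ and $g$ and repeat the first part of the proof of Lemma \ref{lem:nc}. By \eqref{eq:scales} the claim takes the place of tameness there, and we reach a contradiction. So $M_j=O(N_j)$. A second use of the claim then gives tameness in $B_{R/2}$. It remains to prove the claim.

\smallskip
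\emph{Step 1}. Near the origin $\|E_j,gE_j\|_a=O(\ell_j^{1+a})$ for all $g\in\mathcal G_j$. Let $\rho_j$ be bounded with $\ell_j=o(\rho_j)$. Every limit of $E_j/\rho_j$ is then a $Y$-invariant tangent cone of $E$, hence a copy of an element of $\cC$. By continuity in the scale it is a copy of $\bC$. The same holds for $\rho_j$ comparable to $\ell_j$, because a limit that is a cone is also the limit at some much larger scales.

\smallskip
\emph{Step 2}. The discs $\{g(0):g\in\mathcal G_j\}$ converge in $C^1$ to a disc in $Y$. Let $q_j=g_j(0)$ be the point of the disc nearest to $p_j$, and set
\[\rho_j=|p_j-q_j|+\ell_j,\qquad A_j=(E_j-q_j)/\rho_j,\qquad A_j'=(g_jE_j-q_j)/\rho_j.\]
By Step 1, $A_j'$ converges to a copy $\bC'$ whose spine contains $Y$. If $\rho_j=O(\ell_j)$, then $\|A_j,A_j'\|_a$ is bounded on larger and larger balls. Lemma \ref{lem:liou}(ii) gives $\partial A_j\to\bC'$, and we are done.

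Suppose instead that $\epsilon_j=(\ell_j/\rho_j)^{1+a}\to0$. Then
\begin{equation}\label{eq:close}
\|A_j,A_j'\|_{n,B_5}=O(\epsilon_j).
\end{equation}
If $\rho_j=o(\delta_j)$ this follows from the bound on $M_j$. Otherwise it follows from \eqref{eq:weak}, because $N_j\rho_j^{-n-1}\lesssim(\delta_j/\rho_j)^{n-a}\epsilon_j$. So $\partial A_j\to\bC'$ in this case too. The points $(p_j-q_j)/\rho_j$ converge to a unit vector $q\perp Y$. This vector lies on the spine of $\bC'$, because $\varrho(p_j)=o(\rho_j)$. If $d=k$ this is impossible, which proves the claim in settings (I) and (II).

\smallskip
\emph{Step 3}. In setting (III) we have $A_j'=E^{\rho_jr_j}$. Apply Lemma \ref{lem:excess} to this sequence. Write $\cE_j=\cE(\rho_jr_j)$, and let $\bC_j$, $V$, $P$ be as in that lemma. Put $N_j'=\epsilon_j+\cE_j$.

Consider the region where the distance $|x|$ to the spine of $\bC_j$ exceeds a large multiple of $(N_j')^{1/(n+1)}$. There $\partial A_j'$ is a graph over $\bC_j$ of height $O(N_j'|x|^{-n})$. By \eqref{eq:close} and Allard's theorem, continuing inwards from $|x|\sim1$, the same is true of $\partial A_j$. Hence $\|\bC_j,A_j\|_{n,B_4}=O(N_j')$. If $\cE_j=O(\epsilon_j)$, Lemma \ref{lem:cone}(i) proves the claim.

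Otherwise $\epsilon_j=o(\cE_j)$, and by \eqref{eq:close} the limit field of $A_j$ is also $V$. The argument for \eqref{eq:close}, used at the origin, shows that $A_j'$ differs by $O(\epsilon_j)$ from its translates by vectors of $L_{100Rr_j}$ of length at most $1$. So $V$ is $Y$-invariant up to translation fields, and $P$ is $Y$-invariant. Since $Y$ is a hyperplane of the spine, $P$ is a non-zero multiple of $(y\cdot q)^3$. Thus $P(q)\neq0$, and Lemma \ref{lem:cone}(ii) proves the claim.
\end{proof}

Call a sequence $r_j\to0$ \emph{adapted} if $E^{r_j}\to\bC$ and, in setting (III), the cubic $P$ depends on one variable only. By \eqref{eq:slow} the second condition means that $\sigma(r_j)=o(\cE(r_j))$. Along an adapted sequence $L_{r_j}$ converges to a subspace $Y$ of the spine, and the following holds.

\begin{itemize}
\item[(H)] There is a space $\cW$ of dimension $\dim H_r$, spanned by homogeneous regular fields, with this property. For each $\rho>0$, if $X_j\in H_{\rho r_j}$ and $\|X_j\|_\rho=1$, then $X_j\cdot\nu$ converges strongly in $L^2_{\rm loc}$ to an element of $\cW$. If the $X_j$ are constant, the limit has degree $0$.
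\end{itemize}

In (I), $\cW$ consists of the translation fields, and in (II) we add the rotation fields. In both cases (H) is immediate. In (III), $\cW$ is spanned by the translation fields and $V_{\partial_qP}$, where $q$ is the spine direction orthogonal to $Y$. Here (H) follows from \eqref{eq:slow}, on splitting $X_j$ into its parts tangent and normal to the spine of $\bC_j$.

We record one consequence. Let $r_j$ be adapted, with $\sigma(Rr_j)=O(N_j)$ for each $R$, and let $X_j\in L_{r_j}\oplus H_{r_j}$ be bounded. Then
\begin{equation}\label{eq:prop}
\|X_j\|_1=O(N_j)\quad\Longrightarrow\quad\|X_j\|_R=O(N_j)\text{ for each }R\geq1.
\end{equation}
Indeed, the component of $X_j$ in $L_{Rr_j}$ is $O(N_j)$ in both norms, and on $H_{Rr_j}$ the two norms are comparable by (H).

\begin{Prop}\label{prop:rate}
Let $\beta_0=\sup\{\beta:\sigma(r)=O(r^\beta)\}\in[0,\infty]$. For every $\eta>0$,
\begin{equation}\label{eq:nogrowth}
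\sigma(\rho r)\lesssim\rho^{-\eta}\sigma(r)\qquad(\rho\leq1,\ r\text{ small}).
\end{equation}
If $\beta_0<\infty$, then $\sigma(Rr)=O(\sigma(r))$ for each $R$, and the following holds along adapted sequences. For $X_j\in L_{r_j}$ with $X_j\to y\in Y$, the functions $X_j\cdot\nu/\sigma(r_j)$ converge to a regular field $W_y$ that is homogeneous of degree $\beta_0$ and orthogonal to $\cW$. The linear map $y\mapsto W_y$ is not zero.
\end{Prop}

\begin{proof}
We may assume $\sigma>0$. We show that every $\beta\notin\cD$ is forbidden. Suppose that \eqref{eq:window} holds for $\sigma$, and recall that $\beta\neq0$.

If the limit of $E^{r_j}$ is not a copy of $\bC$, then $\liminf_j\sigma(\rho r_j)$ has a positive lower bound independent of $\rho$. In setting (III), if $P$ depends on at least two variables, then by \eqref{eq:slow} the ratio $\sigma(\rho r_j)/\cE(r_j)$ has a positive limit independent of $\rho$. Both contradict \eqref{eq:window}. So the sequence is adapted.

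Proposition \ref{prop:tame}, \eqref{eq:prop} and Lemma \ref{lem:tilt}, with $N_j=\sigma(r_j)$, give regular limits $W_y$ on all of $\bC$. By strong convergence they are orthogonal to $\cW$ in $L^2(B_1)$, and they are not all zero. Splitting $X_j$ according to $L_{\rho r_j}\oplus H_{\rho r_j}$ and using (H), we obtain
\[\rho^{-n/2}\dist_{L^2(B_\rho)}(W_y,\cW)\leq|y|\limsup_j\frac{\sigma(\rho r_j)}{\sigma(r_j)}\qquad(\rho>0).\]
Together with \eqref{eq:window} this forces $\beta\in\cD$, a contradiction.

Lemma \ref{lem:rate} now gives \eqref{eq:nogrowth}. It also bounds the ratio above by a multiple of $\rho^{\beta}$, for $\rho\leq1$ if $\beta<\beta_0$, and for $\rho\geq1$ if $\beta>\beta_0$. So the previous paragraph applies to every adapted sequence, and it shows that $W_y$ has degree $\beta_0$.
\end{proof}

\section{Approximation}

We now compare different leaves. For $p\in K$ let $t(p)$ be the parameter of the leaf through $p$, and let $\Theta(p)$ be the density of that leaf at $p$. For $p,p'\in K$ we define the gap
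\[G(p,p',r)=r^{-1}\sup\{\dist(q,\partial E_{t(p')}):\ q\in\partial E_{t(p)}\cap B_r(p),\ \varrho(q)>c_nr\}.\]
Keep $0\in K$ and $E=E_{t(0)}$. Consider sequences
\begin{equation}\label{eq:seq}
r_j\to0,\qquad p_j\in K\cap B_{r_j},\qquad\liminf_j\Theta(p_j)\geq\Theta(0),\qquad z_j=p_j/r_j\to z.
\end{equation}
Write $E_j=E^{r_j}$, $E_j'=E_{t(p_j)}/r_j$ and $G_j=G(0,p_j,r_j)$. The first lemma is the cone splitting of \cite{CMS}.

\begin{lem}\label{lem:split}
$E_j$ and $E_j'$ converge to the same cone, and $z$ lies on its spine. For every $\rho_j\to0$, all limits of $(E_j'-z_j)/\rho_j$ are cones.
\end{lem}

\begin{proof}
Let $\bC_0$ and $F$ be the two limits. They are nested, so by (MP) the blow down of $F$ is $\bC_0$. The density of $F$ at $z$ is at least $\Theta(0)$. The monotonicity formula then gives $F=\bC_0+z$, and also the last assertion. By dilation, $\bC_0+\xi z$ lies on one side of $\bC_0$ for all $\xi>0$. So the bounded Jacobi field $z\cdot\nu$ has a sign, and it vanishes by (PJ).
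\end{proof}

\begin{Prop}\label{prop:secant}
In any of the settings (I)--(III), assume \eqref{eq:seq} with $r_j$ adapted.
\begin{itemize}
\item[(i)] If $0<\beta<\beta_0$, then $G_j=O(r_j^\beta)$.
\item[(ii)] If $\beta_0<1$, then $z\in Y$ and $W_z=0$.
\item[(iii)] In setting (II) with $\beta_0=1$, the vector $z$ lies in the zero set of a non-zero quadratic form on the spine. The form depends only on the map $y\mapsto W_y$.
\end{itemize}
\end{Prop}

\begin{proof}
Let $N_j=r_j^\beta$ in (i), and $N_j=\sigma(r_j)$ in (ii) and (iii). Choose $X_j=X_j'+w_j$, with $X_j'\in L_{r_j}$ and $w_j\in H_{r_j}$ constant, such that $g_j=\exp X_j$ sends $0$ to $z_j$ and $X_j\to z$. In (I) and (III) we simply take $X_j=z_j$. In (II) we use the inverse function theorem. Set
\[D_j=N_j+G_j+\|w_j\|_1.\]
Then $D_j\to0$ by Lemma \ref{lem:split}, and $(E_j)$ is $D_j$-tame by Proposition \ref{prop:tame}.

\smallskip
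\emph{Step 1}. By Lemmas \ref{lem:apriori}(ii) and \ref{lem:nc}, we have $|E_j\Delta E_j'|=O(D_j)$ locally. The graph of $\partial E_j'$ over $\partial E_j$, divided by $D_j$, converges to a regular field of one sign. By Lemma \ref{lem:lin} this field is $c\psi$. By \eqref{eq:prop} and Lemma \ref{lem:tilt}, $X_j\cdot\nu/D_j$ converges to a regular field $W$.

Let $F_j=g_j^{-1}E_j'$. Then $|E_j\Delta F_j|=O(D_j)$ locally, and the limit field of the pair $E_j,F_j$ is
\begin{equation}\label{eq:v}
v=c\psi-\int_0^1W(\cdot+\xi z)\,d\xi.
\end{equation}

\smallskip
\emph{Step 2}. We show that $v$ contains no degree below $1$. The reason is that both $E_j$ and $F_j$ are conical at $0$ at all small scales. Fix $\eta>0$ with $\cD\cap[1-\eta,1)=\emptyset$, and put $f_j(\rho)=\rho^{-n-1}|(E_j\Delta F_j)\cap B_\rho|$. It suffices to prove that $\sup_{\rho\leq1}\rho^\eta f_j(\rho)=O(D_j)$.

Suppose not. The supremum is then attained at some $\rho_j\to0$. Put $\hat N_j=f_j(\rho_j)$. For each $R>0$ and large $j$ we have
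\[f_j(R\rho_j)\leq R^{-\eta}\hat N_j,\qquad\sigma(R\rho_jr_j)\lesssim(R\rho_j)^{-\eta}D_j=o(\hat N_j),\]
where the second bound uses \eqref{eq:nogrowth}. By Lemma \ref{lem:split} the limits of $E_j/\rho_j$ and $F_j/\rho_j$ are both cones, so the first bound gives $\hat N_j\to0$. Then $E_j/\rho_j$ is $\hat N_j$-tame by Proposition \ref{prop:tame}. Lemma \ref{lem:nc} produces a non-zero regular field $\hat v$ with $\int_{B_R}|\hat v|\leq R^{n+1-\eta}$ for all $R>0$. This is impossible, as $1-\eta\notin\cD$.

\smallskip
\emph{Step 3}. If $W$ is a finite sum of modes, the integral in \eqref{eq:v} equals $W+\frac12\partial_zW+\frac16\partial_z^2W+\cdots$. Suppose that all degrees of $W$ lie in $[0,1)$. Then $v=0$ by Step 2. Looking at the top degree gives $W=0$, and then $c=0$.

If $N_j=o(D_j)$, then $W$ is the limit of $w_j\cdot\nu/D_j$ and has degree $0$ by (H). So $W=0$ and $c=0$. By strong convergence $G_j+\|w_j\|_1=o(D_j)$, which is absurd. Hence $D_j=O(N_j)$. This proves (i).

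In (ii) and (iii) we may therefore normalise by $\sigma(r_j)$. We have $\|w_j\|_1=O(\sigma(r_j))$, whereas on unit vectors of $H_{r_j}$ the norm $\|\cdot\|_1$ is much larger than $\sigma(r_j)$. So $w_j\to0$ and $z\in Y$. Thus $W=W_z+W'$, where $W'\in\cW$ has degree $0$. If $\beta_0<1$ then $W=0$, and orthogonality gives $W_z=0$.

In (iii), \eqref{eq:quad} shows that $W_y=V_{Q_y}$, where $Q_y$ is a cubic depending linearly on $y$. Also $W'$ is a translation field. The part of $v$ of degree $0$ vanishes, so $\partial_zQ_z=0$. This is a system of quadratic equations for $z$. If it held for all $z$, the vector field $(Q_{e_1},\dots,Q_{e_k})$ on $\R^k$ would be a Killing field, hence affine. But it is homogeneous cubic and non-zero.
\end{proof}

For a tangent cone $\bC_0$ at a point of $K$, put $\kappa(\bC_0)=\gamma(C)$ if $\bC_0$ is a copy of $C\times\R^k\in\cC$, and $\kappa(\bC_0)=\kappa_n$ otherwise.

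\begin{Prop}\label{prop:main}
For the point $0\in K$ there is $\beta\geq0$ with the following property. Every sequence $r_j\to0$ has a subsequence, with tangent cone $\bC_0$, for which there is a set $Z$ such that:
\begin{itemize}
\item $Z$ is a linear subspace, or the zero set of a non-zero quadratic form on a subspace;
\item $\dim Z<s+1+\kappa(\bC_0)+\beta$;
\item for all points $p_j$ as in \eqref{eq:seq}, we have $z\in Z$ and $G_j=O(r_j^\beta)$.
\end{itemize}
(A quadric in $\R^k$ is counted as having dimension $k-1$.)
\end{Prop}

\begin{proof}
In each of the following three situations a tilt tends to zero, so all tangent cones are copies of one $\bC\in\cC$. The bound on $G_j$ then comes from Proposition \ref{prop:secant}(i).

\emph{$\bC$ satisfies (a), and $\beta_0\geq1$ in (I).} Let $Z$ be the spine, and choose $\beta\in(0,1)$ with $k<s+1+\gamma+\beta$.

\emph{$\bC$ satisfies (b), fast case.} In setting (II) we have $\beta_0>0$ by \eqref{eq:fast}. Hence $\beta_0\geq1$ by Proposition \ref{prop:rate} and \eqref{eq:quad}. If $\beta_0>1$, let $Z$ be the spine and take $\beta\in(1,\beta_0)$. If $\beta_0=1$, let $Z$ be the quadric of Proposition \ref{prop:secant}(iii) and take $\beta=\frac12$. In both cases $\dim Z<s+3+\beta$.

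\emph{$\bC$ satisfies (b), slow case, and $\beta_0>0$ in (III).} We first note a fact valid throughout the slow case. By \eqref{eq:slow}, the tilt of setting (I) is comparable to $\cE$ whenever $E^{r_j}\to\bC$. So its exponent is $0$, and its fields $W_y$ are a fixed non-zero multiple of $V_{\partial_yP}$. Proposition \ref{prop:secant}(ii) gives
\begin{equation}\label{eq:P}
\partial_zP=0.
\end{equation}
In the present situation $\sigma=o(\cE)$ in setting (III), so all sequences are adapted. Let $Z$ be the hyperplane \eqref{eq:P} of the spine, which has dimension $s+3$. Take any $\beta\in(0,\beta_0)$.

If none of these situations occurs we take $\beta=0$, and $G_j\to0$ by Lemma \ref{lem:split}. There are three possibilities for $\bC_0$.
\begin{itemize}
\item If its spine has dimension at most $s+2$, let $Z$ be the spine. This suffices because $\kappa_n>1$.
\item If it satisfies (a), then $\beta_0<1$ in (I). Let $Z=\{y:W_y=0\}$, which has dimension at most $k-1<s+1+\gamma$.
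\item If it satisfies (b), we are in the slow case with $\beta_0=0$ in (III). If $P$ depends on at least two variables, define $Z$ by \eqref{eq:P}. Otherwise the sequence is adapted for (III), and we take $Z=\{y\in Y:W_y=0\}$. Either way $\dim Z\leq k-2<s+3$.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fam}]
We use a covering argument of the type in \cite{CMS,FRS}. Fix $p\in K$, and let $\beta$ be given by Proposition \ref{prop:main}. We may take $\beta$ rational. Only finitely many pairs $(\dim Z,\kappa(\bC_0))$ occur. So there is a finite set $\mathcal K$ of rationals that contains, for each pair, some $\kappa<\kappa(\bC_0)$ with $\dim Z<s+1+\kappa+\beta$.

Each set $Z\cap\overline B_1$ is covered by $O(\theta^{-\dim Z})$ balls of radius $\theta$, with a dimensional constant. By Lemma \ref{lem:split} and the Harnack inequality, if $G_j>0$ then the gap between the two leaves, divided by $G_j$, converges to a positive Jacobi field on $\bC_0$. To this field we apply (PJ).

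Now fix a small rational $\theta$. Arguing by contradiction, we find a rational $\delta>0$ with the following property. For each $r\leq\delta$ there is $\kappa=\kappa(p,r)\in\mathcal K$ such that the set $S=\{p'\in K\cap B_r(p):\Theta(p')>\Theta(p)-\delta\}$ satisfies:
\begin{itemize}
\item[(1)] $S$ is a union of at most $\theta^{-(s+1+\kappa+\beta)}/(2\,\#\mathcal K)$ sets of diameter less than $\theta r$;
\item[(2)] $G(p,p',r)\leq\theta^{1+\kappa}G(p,p',\theta r)$ and $G(p,p',r)\leq r^\beta/\delta$ for all $p'\in S$.
\end{itemize}

Split $K$ into countably many sets $K'$ of diameter less than $\delta$, on each of which $\beta,\mathcal K,\theta,\delta$ are constant and $\Theta$ varies by less than $\delta$. It suffices to treat one such $K'$.

Put $r_i=\theta^i\delta$. We subdivide $K'$ inductively. A piece of generation $i$ has diameter less than $r_i$. We split it first according to the value $\kappa_i$ of $\kappa(\cdot,r_i)$, and then by (1). A piece $A$ of generation $i$ thus determines $\kappa_0,\dots,\kappa_{i-1}$, and we give it the weight
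\[w(A)=\prod_{l<i}\theta^{s+1+\kappa_l+\beta}.\]
By (1), the weights of generation $i$ sum to at most $2^{-i}$. For $p,p'\in A$, the separation of the leaves and (2) give
\[|t(p)-t(p')|\lesssim G(p,p',r_0)\lesssim\prod_{l<i}\theta^{1+\kappa_l+\beta}.\]
So $t(A)$ lies in an interval $I_A$ with $r_i^s|I_A|\lesssim w(A)$. Hence $\int\sum_Ar_i^s\,\chi_{I_A}(t)\,dt\lesssim2^{-i}$, and the integrand tends to $0$ for almost every $t$. The pieces $A$ with $t\in I_A$ cover $K'\cap\partial E_t$. Therefore $\mathcal H^s(K'\cap\partial E_t)=0$ for almost every $t$.
\end{proof}

\appendix
\section{Auxiliary results}

\begin{lem}\label{lem:rate}
Let $f>0$ be bounded near $0$. Suppose that, for each $L$, we have $f(r')\lesssim_Lf(r)$ for $r'\in[r/L,r]$ and $r$ small. Let $\beta$ be forbidden for $f$, and put $g(r)=r^{-\beta}f(r)$. If $g$ is bounded near $0$, then $g(r')\lesssim g(r)$ for all small $r'\leq r$. Otherwise $g(r)\to\infty$ as $r\to0$, and $g(r')\lesssim g(r)$ for all small $r'\geq r$.
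\end{lem}

\begin{proof}
There are $L$ and $r_1$ such that each $r\leq r_1$ has a successor in $[r/L,Lr]$ at which $g$ is more than twice as large. A chain of successors either reaches $(r_1,Lr_1]$, or tends to $0$ with $g\to\infty$. If a chain starting at $r'$ crosses $r$, it meets $[r/L,r]$, and so $g(r')\lesssim g(r)$.

If $g$ is bounded, all chains are of the first kind, and the first assertion follows. Otherwise some chain is of the second kind. It meets $[r/L,r]$ for all small $r$, so $g(r)\to\infty$. Then every chain that starts close enough to $0$ is of the second kind, and the second assertion follows.
\end{proof}

\begin{lem}\label{lem:apriori}
Let $E_j,F_j\to\bC$ be sequences of minimisers, and let $0<N_j\to0$.
\begin{itemize}
\item[(i)] If the mean curvatures differ by $O(N_j)$ and $|E_j\Delta F_j|=O(N_j)$ locally in an open set, then $\|E_j,F_j\|_n=O(N_j)$ locally in that set.
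\item[(ii)] Suppose that $E_j$ and $F_j$ are nested and have the same mean curvature, and that $h=O(N_j)$ on $\partial E_j\cap B_1\cap\{\varrho>c_n\}$. Then $\|E_j,F_j\|_b=O(N_j)$ locally in $\R^{n+1}$, for some $b=b(n)\geq n$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Fix $p\in\partial E_j$. The ball of radius $h(p)$ about $p$ misses $\partial F_j$, so the density estimates for $E_j$ give $h^{n+1}\lesssim N_j$. This suffices if $\varrho^{n+1}\leq\Lambda N_j$. If $\varrho^{n+1}>\Lambda N_j$ with $\Lambda$ large, then $\partial F_j$ is a small graph over $\partial E_j$ in a ball about $p$ of radius comparable to $\varrho$. The interior $L^1$--$L^\infty$ estimate gives $h\lesssim N_j\varrho^{-n}$.

(ii) Fix $p\in\partial E_j$ in a bounded set, and let $\omega(r)$ be the supremum of $h$ on $\partial E_j\cap B_r(p)\cap\{\varrho>c_nr\}$. The Harnack inequality on the connected regular part of $\bC$ gives $\omega(1)=O(N_j)$.

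There are dimensional constants $\epsilon$ and $b$ such that, for large $j$ and $r\leq1$, the bound $\omega(r)\leq\epsilon r$ implies $\omega(r/2)\leq2^b\omega(r)$. Indeed, along a sequence of counterexamples the two rescaled boundaries would have the same limit by (MP), and the Harnack inequality would give a contradiction.

Starting from $r=1$, halve $r$ until $\omega(r)>\epsilon r$ or $\varrho(p)>c_nr$. At that scale $\varrho(p)+h(p)\lesssim r$ and $h(p)\lesssim\omega(r)\lesssim N_jr^{-b}$.
\end{proof}

\end{document}
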